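# The ball is not the worst shape for lattice covering in dimension six or in high dimensions

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

For a convex body $K\subset\mathbb R^n$, let $\vartheta(K)$ be the minimum of $\operatorname{vol}K/\det\Lambda$ over lattices $\Lambda$ with $K+\Lambda=\mathbb R^n$. The ball $B^n$ is *pessimal* if it maximizes $\vartheta$ among origin-symmetric convex bodies. It is *locally pessimal* if it does so in a Hausdorff neighbourhood of itself.

**Previous results.** L. Fejes Tóth showed that the disk is pessimal. Kallus [K] proved that the ball is locally pessimal for $n=3$, but not for $n=4,5$. His method needs the optimal lattice covering by balls. This was recently determined for $n=6$ by Garber [G], and is unknown for $n\ge7$. To my knowledge, pessimality of the ball had not been decided in any dimension $n\ge6$.

In high dimensions, the best upper bound I know of, even for balls, is OpenAI's $\vartheta(K)\le Cn\log n$ [O1], which improves on Li and Liu [LL]. Li and Liu also constructed symmetric bodies with $\vartheta(K)\ge cn\log n$, and [O2] obtains such a bound for translative coverings. These results are stated with unspecified constants and do not separate the ball from the worst body. For *non-lattice* coverings by balls, Dumer [D] achieved density $(\frac12+o(1))n\log n$.

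**New results.**

**Theorem 1.** For every $\varepsilon>0$, a Haar-random lattice in $\mathbb R^n$ gives a covering by balls of density at most $(\frac12+\varepsilon)n\log n$, with probability tending to $1$. In particular,
$$\vartheta(B^n)\le(\tfrac12+o(1))\,n\log n .$$

**Theorem 2.** There are origin-symmetric convex bodies $K_n\subset\mathbb R^n$ with
$$\vartheta(K_n)\ge(\tfrac34-o(1))\,n\log n .$$

**Corollary.** The ball is not pessimal in any sufficiently large dimension. Indeed, $\vartheta(K_n)\ge(\frac32-o(1))\,\vartheta(B^n)$.

**Theorem 3.** The ball $B^6$ is not locally pessimal.

Thus non-pessimality of the ball extends from dimensions 4 and 5 to all but finitely many dimensions, with a constant-factor gap. The local question is now settled wherever the optimal lattice is known. Local pessimality for $n\ge7$ and Kallus's global conjecture for $n=3$ are not decided here.

**Conventions.** Logarithms are natural and $L=\log n$. In Sections 2 and 3, $\varepsilon\in(0,1/10)$ is fixed and $n$ is large. The letters $c,C$ denote positive absolute constants, and "whp" means with probability $1-o(1)$. Measures on tori are Haar probability measures. All other notation is local to its section.

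## 2. Proof of Theorem 1

Let $\Lambda$ be Haar-random of determinant 1. We use two known results.

* **Smoothing** (Ordentlich–Regev–Weiss [ORW, Theorem 1.1]). Let $n>25$ and $\eta,\delta\in(0,1)$. If a convex body $D$ has volume at least $2^{66}(\eta\delta)^{-6.5}n^3$, then with probability at least $1-\delta$ every coset $x+\Lambda$ has $(1\pm\eta)\operatorname{vol}D$ points in $D$. Consequently, for fixed $A$, any $n^A$ given convex bodies of volume at least $e^{L^2/4}$ are whp all counted with relative error at most $n^{-A}$, by every coset.
* **Mean values** (Siegel, Rogers [R]). For $j<n$ and measurable $F\ge0$, the expected sum of $F$ over linearly independent $j$-tuples in $\Lambda$ is $\int F$.

We show that a random ellipsoid of volume about $\theta=(\frac12+\varepsilon)nL$ selects points almost independently from a much larger, equidistributed set of lattice points. Randomizing the ellipsoid is inspired by Klartag's work on packing [Kl]. Lemma 6 uses Chen–Stein resampling and a Laplace-transform argument in the style of Janson's inequality.

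### 2.1. Equidistribution in a shell

Let $r_0$ be the radius of the ball of volume 1. Put $\hat y=y/|y|$ and $s(y)=n\log(|y|/r_0)$. Lebesgue measure is $e^s\,ds$ times the uniform probability measure in $\hat y$. Set
$$a=\log\theta-L^2/2,\qquad \Omega=\{y:|s(y)-a-L^2|\le L^{3/2}\},\qquad \mathcal C(x)=(x+\Lambda)\cap\Omega .$$
Let $\phi(t)=(1+e^{L^3t})^{-1}$, so that $|\phi'|\le L^3\phi$ and $|\phi''|\le L^6\phi$. With $h$ standard normal, define
$$p(s)=\mathbb E\big[\phi(s-a+Lh)1_{|h|\le2L}\big],\qquad m(s)=\mathbb E\big[h\,\phi(s-a+Lh)1_{|h|\le2L}\big].$$
Then $|m|\le2Lp$ and $|p'|,|m'|\le2L^4p$. Substituting $t=s-a+Lh$ gives
$$\theta_1:=\int_\Omega p(s(y))\,dy=\theta\iint_{\substack{|h|\le2L\\|t-L(h+L)|\le L^{3/2}}}\phi(t)e^t\,\frac{e^{-(h+L)^2/2}}{\sqrt{2\pi}}\,dt\,dh=(1+o(1))\theta .$$
Call $y,y'$ *linked* if $\langle\hat y,\hat y'\rangle^2>n^{-1/5}$.

**Lemma 4.** Whp the following hold.

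(a) Every nonzero vector of $\Lambda$ has length at least $r_0/2$.

(b) For all $x$, $|\mathcal C(x)|\le e^{L^2}$. Moreover, for $w\in\{p,m\}$ and every monomial $P$ of degree at most 8,
$$\Big|\sum_{y\in\mathcal C(x)}w(s(y))P(\hat y)-\int_\Omega w(s(y))P(\hat y)\,dy\Big|\le n^{-30}.$$

(c) Outside a set of $x$ of measure at most $n^{-n}$, the set $\mathcal C(x)$ does not contain $\ell=\lceil n^{1/4}\rceil$ linked pairs whose $2\ell$ points are linearly independent.

*Proof.* Part (a) follows from the mean value formula with $j=1$.

For (c), unfold the first point of a tuple over $\mathbb R^n$, and apply the mean value formula to its differences from the other points. The expected measure of the exceptional set is at most
$$\big(2e^{-n^{4/5}/2}(\operatorname{vol}\Omega)^2\big)^\ell\le e^{-n^{1.05}/3}.$$
Markov's inequality gives (c).

For (b), divide $\Omega$ into subshells of $s$-width between $n^{-40}$ and $2n^{-40}$. Let $D=RB^n$ be a ball bounding one of them. The Hessian of $P$ has norm at most 56 on $B^n$. Hence, on $D$, the function $P(y/R)$ is a difference of two strictly concave functions with values in $[0,61]$, the second being $30(2-|y/R|^2)$.

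The superlevel sets of these functions are convex and nested. Apply smoothing, with relative error $n^{-80}$, to those of volume $jn^{-80}\operatorname{vol}D$ for $1\le j\le n^{80}$. Over all $D$ and $P$, this is polynomially many sets. By sandwiching, every superlevel set is counted with error $O(n^{-80}\operatorname{vol}D)$. Integrating over levels gives the same error for the sum of $P(y/R)$ over $(x+\Lambda)\cap D$.

Subtracting consecutive balls and using homogeneity of $P$, we get an error of $O(n^{-40})$ times the volume on each subshell. There $P(\hat y)=P(y/R)+O(n^{-40})$, and $w$ varies by $O(L^4n^{-40}p)$. The total error is $O(L^4n^{-40}\theta)$. The bound on $|\mathcal C(x)|$ follows from the count for the outer ball. ∎

Fix such a $\Lambda$, and fix $x$ outside the exceptional set in (c). All estimates below are uniform in these choices. Write $\mathcal C(x)=\{y_i\}$, $s_i=s(y_i)$, $p_i=p(s_i)$ and $m_i=m(s_i)$.

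Let $H$ be the space of traceless symmetric matrices with the Hilbert–Schmidt inner product, and let $d=\dim H\sim n^2/2$. Define unit vectors
$$Y(y)=c_n(\hat y\hat y^{T}-\mathrm{Id}/n)\in H,\qquad c_n=(1-1/n)^{-1/2}.$$
Put $Y_i=Y(y_i)$ and $\rho_{ij}=\langle Y_i,Y_j\rangle=c_n^2(\langle\hat y_i,\hat y_j\rangle^2-1/n)$. Unlinked pairs satisfy $|\rho_{ij}|\le n^{-1/5}$.

For uniform $\hat y$, the vector $Y(y)$ has mean zero and covariance $\mathrm{Id}/d$, because $H$ is an irreducible $O(n)$-module. So (b) gives, for unit $A,A'\in H$ and every $j$,
$$\begin{aligned}
&\sum_ip_i=(1+o(1))\theta,&&\sum_im_i\langle A,Y_i\rangle=O(n^{-20}),\\
&\sum_ip_i\rho_{ij}^4\le C\theta n^{-4},&&\sum_ip_i\langle A,Y_i\rangle\langle A',Y_i\rangle=\frac{\theta_1}{d}\langle A,A'\rangle+O(n^{-20}).
\end{aligned}\tag{1}$$

Set $\kappa=2$ if $\operatorname{dist}(2x,\Lambda)\le n^{-1/4}r_0$, and $\kappa=1$ otherwise. Doubling preserves Haar measure, so $\kappa=2$ on a set of measure at most $n^{-n/4}$.

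**Lemma 5.** There is an index set $I$ with $\sum_{i\notin I}p_i\le C\theta n^{-1/4}$ such that each member of $I$ is linked to at most $\kappa$ members of $I$, itself included.

*Proof.* Take a maximal family of linked pairs whose points are linearly independent. By (c), their span $W$ has dimension less than $2\ell$. By (b), $\sum p_i|\mathrm{proj}_W\hat y_i|^2\le C\theta n^{-3/4}$. Let
$$I=\{i:|\mathrm{proj}_W\hat y_i|\le n^{-1/4}/10\}.$$
Markov's inequality gives the weight bound.

Suppose distinct $i,j\in I$ are linked. By maximality, the projections of $y_i,y_j$ to $W^\perp$ are parallel. Both points have norm $r_0(1+O(L^2/n))$, so $|y_i\pm y_j|\le n^{-1/4}r_0$ for one choice of sign. The minus sign contradicts (a). The plus sign forces $\kappa=2$, and by (a) it occurs for at most one $j$. ∎

### 2.2. A Poisson bound

Let $G$ be a standard Gaussian vector in $H$. Put
$$g_i=\langle G,Y_i\rangle,\qquad\phi_i(g)=\phi(s_i-a+Lg),\qquad N(G)=\sum_{i\in I}\phi_i(g_i).$$

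**Lemma 6.** $\mathbb P(N\le1)\le\exp(-(1-o(1))\theta/\kappa)$.

*Proof.* Let $Z(t)=\mathbb Ee^{-tN}$. Replacing the component of $G$ along $Y_i$ by an independent standard normal $h$ preserves the law of $G$. Therefore
$$-Z'(t)=\sum_{i\in I}\mathbb E\big[\phi_i(h)\,e^{-tN(G+(h-g_i)Y_i)}\big].\tag2$$

The event $\mathcal G=\{\|G\|\le n,\ \max_i|g_i|\le n^{2/3}\}$ fails with probability at most $e^{-n^{5/4}}$. Fix $G\in\mathcal G$. By (1), $\sum p_ig_i^2\le3\theta$. Hence the indices outside
$$I_G=\{i\in I:|g_i|\le n^{1/10}\}$$
have total $p$-weight at most $C\theta n^{-1/5}$.

Let $i\in I_G$, $|h|\le2L$ and $\zeta=h-g_i$, so that $|\zeta|\le2n^{1/10}$. If $j$ is not linked to $i$, written $j\not\sim i$, then $L^4|\zeta\rho_{ij}|=o(1)$. Apply Taylor's theorem to these terms of $N$, and bound each linked term by 1. This gives
$$N(G+\zeta Y_i)\le\kappa+N(G)+\Delta_i,\qquad
\Delta_i=\sum_{j\in I,\ j\not\sim i}\big(\phi_j'(g_j)\zeta\rho_{ij}+L^8\phi_j(g_j)\zeta^2\rho_{ij}^2\big).$$

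We claim that
$$\sum_{i\in I_G}\mathbb E_h\big[\phi_i(h)1_{|h|\le2L}\Delta_i\big]\le N(G)/L^2.\tag3$$
By (1), the quadratic terms contribute at most $CL^8n^{1/5}\theta n^{-2}N(G)$. In the linear terms, $\phi_j'(g_j)$ has coefficient
$$\sum_{i\in I_G,\ i\not\sim j}(m_i-p_ig_i)\rho_{ij}.$$
Taken over *all* indices $i$, this sum would be $-\theta_1g_j/d+O(n^{-19})=O(Ln^{-1/3})$. The omitted indices have weight at most $C\theta n^{-1/5}+2$. By Hölder's inequality and (1), they contribute at most
$$(CL^2\theta)^{1/2}(C\theta n^{-1/5})^{1/4}(C\theta n^{-4})^{1/4}=O(L^2n^{-1/20})$$
in absolute value. Since $|\phi_j'|\le L^4\phi_j$, this proves (3).

Restrict (2) to $\mathcal G$, $i\in I_G$ and $|h|\le2L$, and use $e^{-t\Delta_i}\ge1-t\Delta_i$. For $0\le t\le L$ we obtain
$$-Z'(t)\ge(1-o(1))\,\theta e^{-\kappa t}\big(Z(t)-e^{-n^{5/4}}\big)+Z'(t)/L .$$
If $Z(L)\ge e^{-\theta}$, this gives $-Z'/Z\ge(1-o(1))\theta e^{-\kappa t}$ on $[0,L]$. So in either case $Z(L)\le e^{-(1-o(1))\theta/\kappa}$. Finally, $\mathbb P(N\le1)\le e^LZ(L)$. ∎

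### 2.3. From an almost covering to a covering

Let $M=\mathrm{Id}+(2Lc_n/n)G$ and
$$E=\{y:y^TMy\le r_0^2e^{2(a+1/L)/n}\}.$$
Whp $\|G\|_{\rm op}\le3\sqrt n$ and $\|G\|^2=n^2/2+O(n^{3/2})$. Then $M$ is positive definite and, since $\operatorname{tr}G=0$, we have $\log\det M=-L^2+o(1)$. So $E$ is an ellipsoid of volume $(1+o(1))\theta$.

We have $y_i^TMy_i=|y_i|^2(1+2Lg_i/n)\le r_0^2e^{2(s_i+Lg_i)/n}$. Thus $y_i\notin E$ implies $\phi_i(g_i)\le e^{-L^2}$. If $x+\Lambda$ misses $E$, it follows that $N\le1$. By Lemma 6, the expected fraction of space not covered by $E+\Lambda$ is at most
$$n^{-n}+e^{-(1-o(1))\theta}+n^{-n/4}e^{-(1-o(1))\theta/2}\le n^{-(1/2+\varepsilon/3)n}.$$

Map $E$ to a ball by a linear map of determinant 1. Since $G$ is independent of $\Lambda$, the image lattice is again Haar-random. By Markov's inequality, whp a Haar-random lattice leaves a fraction at most
$$n^{-(1/2+\varepsilon/4)n}\tag4$$
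uncovered by balls of volume $(1+\varepsilon)\theta$. Let $R$ be their radius. Whp the lattice also satisfies (a). By smoothing for balls of volume $e^{L^2+j}$, whp every ball of radius $R+jr_0/n$, $1\le j\le n$, contains at most $2e^{L^2+j}$ lattice points.

Suppose some $x_0$ is farther than $R+\varepsilon r_0/n$ from the lattice. Let $z$ be uniform in the ball of radius $r_0/(L^2\sqrt n)$. For a unit vector $u$ and $t>0$, the standard cap bound gives $\mathbb P(\langle u,z\rangle\ge tr_0/n)\le e^{-t^2L^4/2}$. So $x_0+z$ is within $R$ of the lattice with probability at most
$$2e^{L^2+1}\Big(e^{-\varepsilon^2L^4/2}+\sum_{j\ge1}e^{j-j^2L^4/2}\Big)<\frac12 .$$
By (a), this small ball embeds in the torus. The uncovered fraction is therefore at least $\frac12(L^2\sqrt n)^{-n}$, contradicting (4).

Hence the covering density is at most $e^\varepsilon(1+\varepsilon)\theta$. As $\varepsilon$ is arbitrary, Theorem 1 follows. ∎

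## 3. Proof of Theorem 2

As in Li and Liu [LL], we intersect a body with Poisson slabs and take a union bound over a net of lattices. Their argument uses about $n^{n/2}$ candidate holes. We first build a body with many flat walls and then adapt the slabs to those walls. This gives about $n^{3n/4}$ effectively independent candidates. The use of walls is motivated by the result of Bukh, Gao, Liu, Pikhurko and Sun [B] that random coverings are less efficient for cubes than for balls.

### 3.1. The base body

Put
$$\beta=L^2,\quad T=L^3,\quad k=16\lceil\sqrt n\,T^3\rceil,\quad\delta=kT^6/n,\quad\lambda=n/T^5,\quad m=\lceil\lambda e^{T^2/2}\rceil .$$
Given vectors $u_1,\dots,u_m$, whose indices we call *walls*, define
$$P=\{y:|\langle u_i,y\rangle|<T\text{ for all }i\},\qquad v(r)=\log\Big(1+\frac{e^{(r-T)/\delta}+e^{(-r-T)/\delta}}{\beta}\Big),$$
$$V(y)=\frac{|y|^2}{2\beta}+\sum_iv(\langle u_i,y\rangle),\qquad\psi(y)=1_P(y)\exp\Big(-\beta\sum_iv(\langle u_i,y\rangle)\Big).$$
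The functions $v$ and $V$ are even and convex. Let $\gamma$ be standard Gaussian measure, and let $\Gamma$ be the probability measure proportional to $\psi\,d\gamma$, equivalently to $1_Pe^{-\beta V}dy$.

Wall $i$ is *active* at $y$ if $T-\delta\le|\langle u_i,y\rangle|<T$. A point $y$ is *regular* if $\big||y|^2-n\big|\le n/T^2$ and between $k$ and $n$ walls are active at $y$.

**Lemma 7.** The $u_i$ can be chosen so that:

(i) any set of at most $\lfloor n/T^3\rfloor$ of them forms a matrix of operator norm at most 2;

(ii) any $n'=n-\lceil n/L\rceil$ of them span a parallelepiped of $n'$-volume at least $L^{-n}$;

(iii) $\int\psi\,d\gamma\ge e^{-C\lambda}$, and the irregular points have $\Gamma$-measure at most $e^{-k/2}$.

*Proof.* Take the $u_i$ independent with law $N(0,\mathrm{Id}/n)$, and note that $m\le e^{T^2}$. A given set violates (i) with probability at most $e^{-n/3}$, by the standard bound for Gaussian matrices.

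The volume in (ii) is a product of independent variables $\chi_j/\sqrt n$ with $j>n/L$. For $b=\lfloor\sqrt n\rfloor$,
$$\mathbb E\chi_j^{-2b}=\prod_{i=1}^b(j-2i)^{-1}\le(2L/n)^b .$$
By Markov's inequality, a given set violates (ii) with probability at most $(2/L)^{bn}$. By union bounds, the event $\mathcal W$ that (i) and (ii) hold has probability at least $1-e^{-n/4}$.

Fix $y$ with $\big||y|^2-n\big|\le n/T^2$. For $|r|<T$ we have $\beta v(r)\le2e^{(|r|-T)/\delta}$. So each of the $m$ independent factors of $\psi(y)$ has mean at least
$$1-\mathbb P(|\langle u_i,y\rangle|>T-1/T)-2e^{-1/(T\delta)}\ge1-Ce^{-T^2/2}.$$
Hence $Z=\int\psi\,d\gamma$ satisfies $\mathbb EZ\ge e^{-C\lambda}$.

After the law of the $u_i$ is weighted by $\psi(y)$, they remain independent, and each wall is active at $y$ with probability of order $\delta e^{-T^2/2}$. The number of active walls then has mean of order $\lambda\delta=kT$. By Chernoff's bound it lies outside $[k,n]$ with probability at most $e^{-k}$.

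The points with $\big||y|^2-n\big|>n/T^2$ have Gaussian measure at most $2e^{-n/(8T^4)}$. So the contribution $Z_{\rm irr}$ of irregular points to $Z$ satisfies $\mathbb EZ_{\rm irr}\le2e^{-k}\mathbb EZ$. Since $Z\le1$,
$$\mathbb E\big[Z1_{\mathcal W}-e^{k/2}Z_{\rm irr}\big]\ge\tfrac12\mathbb EZ .$$
Choose an outcome for which the bracket is at least $\frac12\mathbb EZ$. ∎

Fix these vectors. The convolution $\psi*\gamma$ is even and log-concave, so it is maximal at $0$. This gives $\int e^{\langle w,y\rangle}d\Gamma\le e^{|w|^2/2}$, and hence
$$\Gamma\{\langle w,y\rangle\ge t\}\le e^{-t^2/(2|w|^2)}\qquad(t>0).\tag5$$

Let $U(t)=\operatorname{vol}\{y\in P:V(y)<t\}$, and let $t_0>0$ maximize $e^{-\beta t}U(t)$. Define
$$D=\{y\in P:V(y)<t_0\},\qquad z(y)=\beta e^{V(y)-t_0},\qquad q(y)=e^{-z(y)},\qquad I=\int_Dq .$$
Since $z\le\beta$ on $D$, we have $\operatorname{vol}D\le e^\beta I$.

By (iii), $\int_Pe^{-\beta V}\ge2.4^n$. The region $V\ge n$ contributes at most $e^{-\beta n/2}(4\pi)^{n/2}\le1$ to this integral. By integration by parts, the rest contributes at most $(\beta n+1)e^{-\beta t_0}\operatorname{vol}D$. So the whole integral is at most $n^2e^{-\beta t_0}\operatorname{vol}D$. It follows that
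$$\operatorname{vol}D\ge2^ne^{\beta t_0},\qquad\operatorname{vol}A\le n^2\,\Gamma(A)\operatorname{vol}D\quad\text{for measurable }A\subset D.\tag6$$
Also $D\subset\sqrt{2\beta t_0}\,B^n$, so $e^{\beta t_0}\le(8\beta t_0)^{n/2}$. This forces $D\subset nB^n$.

Call $y\in D$ *good* if it is regular and $z(y)\ge\beta/100$. Good points have $q(y)=o(1)$. The choice of $t_0$ gives $U(t_0-\log100)\le100^{-\beta}\operatorname{vol}D$. Together with (iii) and (6), this yields
$$\operatorname{vol}\{y\in D:y\text{ is not good}\}\le e^{-2\beta}I.\tag7$$

### 3.2. The random body

We apply two independent kinds of cuts to $D$.

**Wall cuts.** In each of $R=\lceil\sqrt n\rceil$ rounds, mark each wall independently with probability $n^{-2}$. For every marked wall $i$, remove the points with $|\langle u_i,y\rangle|\ge T-\delta$.

**Slab cuts.** Write $[\xi]$ for the unit point mass at $\xi$. Let $\pi$ be the convolution of $N(0,\mathrm{Id}/\beta)$ with the $m$ measures
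$$[0]+\beta^{-1}e^{-T/\delta}\big([u_i/\delta]+[-u_i/\delta]\big).$$
Then $\int\cosh\langle\xi,y\rangle\,d\pi(\xi)=e^{V(y)}$. On the pairs $(\xi,t)$ with $0\le t\le n|\xi|$, take a Poisson process with the finite, nonatomic intensity
$$\nu=\beta e^{-t_0}\,\pi\otimes([0]+\sinh t\,dt).$$
This is a symmetric version of the Poisson representation of max-stable fields. Each point $(\xi,t)$ of the process, called a *cut*, removes all $y$ with $|\langle\xi,y\rangle|\ge t$.

For $y\in D$, let $C_y$ be the set of pairs $(\xi,t)$ that remove $y$. Then $\nu(C_y)=z(y)$. Put
$$J(y,y')=\tfrac12V(y)+\tfrac12V(y')-V\big(\tfrac{y+y'}2\big).$$
From $\min(\cosh a,\cosh b)\le\cosh\frac{a+b}2+\cosh\frac{a-b}2$ we get
$$\nu(C_y\cap C_{y'})\le\beta\big(e^{-J(y,y')}+e^{-J(y,-y')}\big)\qquad(y,y'\in D).\tag8$$

Let $K$ be what remains of $D$. It is open, convex and symmetric. A good point $y$ survives with probability at least $(1-R/n)q(y)$, so $\mathbb E\operatorname{vol}K\ge(1-o(1))I$. Since $\operatorname{vol}K\le e^\beta I$,
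$$\mathbb P\big(\operatorname{vol}K\ge(1-\varepsilon)I\big)\ge\tfrac12\varepsilon e^{-\beta}.\tag9$$

Set $\theta=(\frac34-2\varepsilon)nL$. By (6), $I/\theta\ge1$.

**Proposition 8.** For every fixed lattice with $\det\Lambda\ge I/\theta$, we have $\mathbb P(K+\Lambda=\mathbb R^n)\le e^{-n^5}$.

*Deduction of Theorem 2.* Suppose $\operatorname{vol}K\ge(1-\varepsilon)I$, and suppose $\overline K+\Lambda=\mathbb R^n$ with $\det\Lambda\ge(1+\varepsilon)I/\theta$. The set $K\subset nB^n$ is symmetric with volume at least 1, so it contains $n^{-3n}B^n$.

The successive minima of $\Lambda$ are at most $2n$. Hence $\Lambda$ has a basis matrix $X$ with columns of length at most $n^2$, and Cramer's rule gives $\|X^{-1}\|\le n^{3n}$. Round the entries of $(1-n^{-2})X$ to multiples of $e^{-n^2}$, obtaining $X'=AX$. Then
$$\|A-(1-n^{-2})\mathrm{Id}\|\le n^{3n+1}e^{-n^2}.$$
So $A\overline K\subset K$. Thus $K+X'\mathbb Z^n=\mathbb R^n$, and $|\det X'|\ge I/\theta$.

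There are at most $e^{2n^4}$ possible matrices $X'$. By (9) and Proposition 8, some outcome has $\operatorname{vol}K\ge(1-\varepsilon)I$ and admits no such $\Lambda$. For that outcome, $\vartheta(\overline K)\ge\frac{1-\varepsilon}{1+\varepsilon}\theta$. As $\varepsilon$ is arbitrary, Theorem 2 follows. ∎

### 3.3. Proof of Proposition 8

We may assume $D+\Lambda=\mathbb R^n$. Note that $\operatorname{vol}D/\det\Lambda\le\theta e^\beta$. Write $\mu$ for the measure on $\mathbb R^n/\Lambda$. All selections below are made measurably, using fixed orderings.

**Step 1: at most $e^k$ vectors of $\Lambda$ have length at most $18\beta$.**

Fix such a vector $w$, and put $\eta=T^2/\sqrt n$. Call wall $i$ exceptional if $|\langle u_i,w\rangle|>\eta T/2$. By (i), fewer than $n/T^3$ walls are exceptional.

Let $y\in D$ be regular, with $|\langle u_i,y\rangle|\le T/4$ for every exceptional wall. By (iii), (5) and (6), this excludes a volume of at most
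$$n^2\big(e^{-k/2}+2ne^{-T^2/128}\big)\operatorname{vol}D\le\tfrac12\det\Lambda .$$
The point $y^*=(y+w)/(1+\eta)$ satisfies
$$|y^*|^2\le|y|^2-2\beta,\qquad|\langle u_i,y^*\rangle|\le\max(|\langle u_i,y\rangle|,T/2)\quad\text{for all }i.$$
Since $m\,v(T/2)\le1$, we get $V(y^*)\le V(y)$, and so $y^*\in D$.

Choose a fundamental domain $F\subset D$. Each of the disjoint sets $F+w$ has at least half its volume in $(1+\eta)D$. So there are at most $2(1+\eta)^n\theta e^\beta\le e^k$ such vectors $w$.

**Step 2: removing overloaded walls.**

Give each $x$ the initial *list* $\mathcal L(x)=(x+\Lambda)\cap D$. The *weight* $q(A)$ of a finite set $A$ is $\sum_{y\in A}q(y)$. Let $X_0$ consist of those $x$ whose list has at most $e^{2\beta}$ points, all good, and weight at most $(1+\varepsilon)\theta$. Unfolding, Markov's inequality and (7) give $\mu(X_0)\ge\varepsilon/2$.

For good $y$, let $S(y)$ be its first $k$ active walls. Wall $i$ is *heavy* for a list if the points $y$ of the list with $i\in S(y)$ have weight greater than $k/16$. A list is *crowded* if, for one of its points $y$, at least $k/2$ walls of $S(y)$ are heavy.

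We construct nested sets $X_j$ and update their lists, using only the first $j$ rounds of marks, so that
$$\mu(X_j)\ge\tfrac\varepsilon2(4n^2)^{-j}\ge e^{-k}\qquad(0\le j\le R).$$
For each crowded $x\in X_j$, choose a set $H(x)$ of $k/2$ heavy walls contained in $S(y)$ for one point $y$ of its list. Call a wall *popular* if it belongs to $H(x)$ for a set of $x$ of measure greater than $n^{-8}\mu(X_j)$. At most $n^9$ walls are popular.

If $k/2$ given walls are active at $y$, then for suitable signs $\langle\sum\pm u_i,y\rangle\ge kT/4$. By (i), $|\sum\pm u_i|^2\le2k$. So by (5) and (6), the $x$ for which every wall of $H(x)$ is popular have measure at most
$$\theta e^\beta n^2(2n^9)^{k/2}e^{-kT^2/64}\le\tfrac12\mu(X_j).$$
Discard them. To every other crowded $x$, assign an unpopular wall $i(x)\in H(x)$.

Let $X_{j+1}$ consist of the uncrowded $x\in X_j$ and those $x$ whose assigned wall is marked in round $j+1$. For the latter, delete from the list all $y$ with $i(x)\in S(y)$. These points are removed by the wall cut.

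Given the earlier rounds, $\mu(X_{j+1})$ is a nonnegative constant plus a sum of independent variables in $[0,n^{-8}\mu(X_j)]$. Its mean is at least $\mu(X_j)/(2n^2)$. By Chernoff's bound, $\mu(X_{j+1})\ge\mu(X_j)/(4n^2)$ except with probability $e^{-n^6/16}$.

A retained crowded list loses weight greater than $k/16$ in each round, and $Rk/16>2\theta$. So, except with probability $Re^{-n^6/16}$, we obtain a set $X=X_R$ such that:

* $\mu(X)\ge e^{-k}$;
* for each $x\in X$, the list $\mathcal L(x)$ is uncrowded and contains every point of $(x+\Lambda)\cap D$ that survives the wall cuts.

Fix such marks from now on. If one of these lists is empty, then $K+\Lambda\ne\mathbb R^n$, so assume none is.

**Step 3: few pairs of lists overlap.**

Call $y,y'\in D$ *close* if $J(y,y')\le10\beta$. Every convex summand of $V$ contributes nonnegatively to $J$. The quadratic summand shows that close points satisfy $|y-y'|\le9\beta$.

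For $T-2\delta\le|r|\le T$ we have $v''(r)\ge c/(\beta\delta^2)$. Also, the midpoint gap of a convex function does not decrease as one endpoint moves away from the other. So a wall $i$ active at $y$ contributes at least
$$\frac c\beta\min\big(1,\langle u_i,y'-y\rangle^2/\delta^2\big)$$
to $J(y,y')$. If $y$ is good and close to $y'$, then all but $C\beta^2k/T^2\le k/4$ walls $i\in S(y)$ therefore satisfy
$$|\langle u_i,y'-y\rangle|\le\sigma:=T\delta/\sqrt k=n^{-3/4+o(1)}.\tag{10}$$

For $x\in X$, let $\mathcal L_1(x,x')$ consist of the points of $\mathcal L(x)$ that are close to a point of $(\pm x'+\Lambda)\cap D$. We claim that, uniformly in $x\in X$,
$$\begin{aligned}
\mu\{x':\mathcal L_1(x,x')\ne\emptyset\}&\le n^{-(1/2-o(1))n},\\
\mu\{x':q(\mathcal L_1(x,x'))>2n\}&\le n^{-(3/4-o(1))n}.
\end{aligned}\tag{11}$$
The first bound holds because $\pm x'-x\in\Lambda+9\beta B^n$ and $\det\Lambda\ge1$.

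For the second, at the cost of a factor 2, assume that the points $y\in\mathcal L(x)$ with a close partner $y'\in x'+\Lambda$ have weight greater than $n$. The list is uncrowded, so each such $y$ has at least $k/4$ non-heavy walls in $S(y)$ that satisfy (10).

If $A$ is a set of fewer than $n'$ non-heavy walls, then
$$\sum_{y\in\mathcal L(x)}q(y)\,|S(y)\cap A|\le nk/16 .$$
So some point with a partner has $|S(y)\cap A|\le k/16$. That point supplies at least $k/8$ new non-heavy walls satisfying (10).

Repeating this, we find points $y_1,\dots,y_h$ with $h\le9n/k$, and $n'$ distinct walls. Each wall is assigned to some $y_j$ and satisfies $|\langle u_i,w_j\rangle|\le\sigma$, where $w_j=y_j'-y_j$. Each $w_j-w_1$ is a lattice vector of length at most $18\beta$.

Record the points $y_j$, their assigned subsets of $S(y_j)$, and the vectors $w_j-w_1$. By Step 1, the number of possible records is at most
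$$n\,(e^{2\beta}2^ke^k)^{9n/k}=e^{O(n)}.$$
Given the record, $w_1$ lies in $9\beta B^n$, and $n'$ of the numbers $\langle u_i,w_1\rangle$ lie in prescribed intervals of length $2\sigma$. By (ii), this confines $w_1$ to a set of volume at most
$$(2\sigma)^{n'}L^n(18\beta)^{n-n'}=n^{-(3/4-o(1))n}.$$
Since $x'\equiv x+w_1\pmod\Lambda$, this proves (11).

**Step 4: a second moment estimate.**

Generate the slab cuts by sampling a Poisson process $\Pi$ of intensity $M\nu$, where $M=\beta^4$, and keeping each of its points with probability $1/M$. Call $x\in X$ *typical* if
$$|\Pi\cap C_y|\ge M(z(y)-1/L)\quad\text{for all }y\in\mathcal L(x).$$
By the Poisson tail bound, this fails with probability at most $e^{2\beta}e^{-\beta^2/2}=o(1)$. For typical $x$ and $y\in\mathcal L(x)$,
$$\mathbb P(y\text{ is removed by a kept cut}\mid\Pi)\ge1-e^{1/L}q(y)\ge e^{-(1+o(1))q(y)}.\tag{12}$$

Let $A_x$ be the event that kept cuts remove all of $\mathcal L(x)$. On this event, $x\notin K+\Lambda$. Put
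$$f_x=\frac{1_{x\text{ typical}}\,1_{A_x}}{\mathbb P(A_x\mid\Pi)},\qquad f=\operatorname*{avg}_{x\in X}f_x,$$
with $f_x=0$ for atypical $x$. Then $\mathbb Ef=1-o(1)$.

For $x,x'\in X$, write $\mathcal L_1=\mathcal L_1(x,x')$ and $\mathcal L_2=\mathcal L(x)\setminus\mathcal L_1$. Let $N$ count the points of $\Pi$ that would remove both a point of $\mathcal L_2$ and a point of $\mathcal L(x')$. By (8), $N$ is Poisson with mean at most $2\beta Me^{4\beta}e^{-10\beta}\le e^{-5\beta}$. Hence
$$\mathbb EM^N=1+o(1),\qquad\mathbb E[NM^N]\le2Me^{-5\beta}.\tag{13}$$

Condition on $\Pi$, and suppose $x,x'$ are typical. Let $A_2$ be the event that kept cuts remove all of $\mathcal L_2$. Let $\tilde A_2\supset A_2$ be the event that this would happen if the $N$ shared points were all kept. Then $\tilde A_2$ is independent of $A_{x'}$, and $\mathbb P(\tilde A_2\mid\Pi)\le M^N\mathbb P(A_2\mid\Pi)$.

Increasing events of independent coins are positively correlated (Harris's inequality). With (12), this gives
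$$\mathbb P(A_x\mid\Pi)\ge\mathbb P(A_2\mid\Pi)\,e^{-(1+o(1))q(\mathcal L_1)}.$$
Therefore
$$\mathbb E[f_xf_{x'}\mid\Pi]\le M^Ne^{(1+o(1))q(\mathcal L_1)}.\tag{14}$$

By (11), (13) and (14), the pairs with $\mathcal L_1\ne\emptyset$ contribute to $\mathbb Ef^2$ at most
$$2e^k\Big(n^{-(1/2-o(1))n}e^{3n}+n^{-(3/4-o(1))n}e^{(1+o(1))(1+\varepsilon)\theta}\Big)\le e^{-n}.\tag{15}$$
Here we used $(1+\varepsilon)\theta\le(\frac34-\varepsilon)nL$. The other pairs contribute at most $1+o(1)$. By Chebyshev's inequality, $f\ge\frac12$ whp.

**Step 5: amplification.**

We use Talagrand's inequality [T]. For an event $\mathcal E$ in a finite product of probability spaces, define
$$d(\omega,\mathcal E)=\sup_{\alpha\ge0,\ \|\alpha\|_2\le1}\ \inf_{\omega'\in\mathcal E}\ \sum_{i:\,\omega_i\ne\omega_i'}\alpha_i .$$
Then $\mathbb P(\mathcal E)\,\mathbb P(d(\omega,\mathcal E)\ge t)\le e^{-t^2/4}$.

Whenever $f_x>0$, choose a set $W_x$ of at most $e^{2\beta}$ kept cuts that remove all of $\mathcal L(x)$. Give each kept cut $b$ the weight $\alpha(b)=\operatorname{avg}_xf_x1_{b\in W_x}$. Then
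$$\sum_b\alpha(b)^2=\operatorname*{avg}_{x,x'}f_xf_{x'}|W_x\cap W_{x'}| .$$
If $\mathcal L_1(x,x')=\emptyset$, then $|W_x\cap W_{x'}|\le N$. By (13)–(15), the expectation of this sum is at most $2Me^{-5\beta}+e^{2\beta-n}\le e^{-4\beta}$. So whp both $f\ge\frac12$ and $\|\alpha\|_2^2\le e^{-3\beta}$.

Any configuration of slab cuts for which $K+\Lambda=\mathbb R^n$ must omit a member of every $W_x$. It therefore omits cuts of total $\alpha$-weight at least $f$.

Represent the kept process as a superposition of finitely many independent, identically distributed Poisson processes, so many that whp none has two points. Regard these as the coordinates of a product space, and let $\mathcal E$ be the covering event. Give each coordinate the weight of its cut, or zero if it has none. Then whp $d(\omega,\mathcal E)\ge\frac12e^{3\beta/2}$. Talagrand's inequality yields
$$\mathbb P(\mathcal E)\le2\exp(-e^{3\beta}/16).$$
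Since $\beta=\log^2n$, adding the failure probability of Step 2 gives a total below $e^{-n^5}$. ∎

## 4. Proof of Theorem 3

**Kallus's criterion.** Suppose the optimal lattice for $B^n$ is unique up to isometry and its Delone cells are simplices. Consider the Delone simplices of maximal circumradius, each translated so that its circumcentre is $0$. For such a simplex $S$ with vertices $x_j$, put $Q_S=\sum_j\alpha_jx_jx_j^T$, where the $\alpha_j$ are the barycentric coordinates of $0$. By the Barnes–Dickson theorem [K, Theorem 1], there is a representation
$$\mathrm{Id}=\sum_{\{\pm S\}}\upsilon_SQ_S,\qquad\upsilon_S\ge0.\tag{16}$$

Suppose that each pair $\{\pm S\}$ has coefficient zero in some such representation. Then, by [K, Theorem 2], some symmetric body strictly containing $B^n$ has the same maximal covering determinant as $B^n$. So does every body between the two, and hence $B^n$ is not locally pessimal. We verify this hypothesis for $n=6$.

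**The lattice.** Garber [G, Theorem 1.2 and §3.2] proved that Vallentin's lattice, studied in [SV], is the unique optimum. Its density is $2.464800\ldots$ and its Delone cells are simplices. In the notation of [G], its Gram matrix is
$$Q=Q_{\mathsf E_6^*}+xR_2+yR_3+zR_4,\qquad x=0.152663\ldots,\quad y=0.328847\ldots,\quad z=0.138274\ldots.$$
Consider the primitive vectors
$$\begin{aligned}r_3&=(-1,-1,2,1,0,-1),&r_4&=(-1,-1,1,2,0,-1),\\r_5&=(1,-1,0,0,2,-1),&r_6&=(0,1,-1,-1,-1,2).\end{aligned}$$
The four integer matrices $Q_{\mathsf E_6^*},R_2,R_3,R_4$ send $r_i$ to $3e_i,4e_i,5e_i,3e_i$, respectively. Thus
$$Qr_i=ae_i,\qquad a=3+4x+5y+3z=5.6697\ldots.$$
So $r_i$ has squared length $2a$, and its reflection $v\mapsto v-v_ir_i$ preserves $\mathbb Z^6$. The vectors $r_3-r_4,\,r_4,\,r_6,\,r_5$ are simple roots of type $A_4$. Hence these reflections generate a group $W\cong S_5$ of lattice isometries, in which the transpositions act as reflections.

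The upper left $2\times2$ block of $Q$ is
$$Q'=\begin{pmatrix}4+6y+3z&1+4y+2z\\1+4y+2z&4+5x+11y+3z\end{pmatrix},\qquad\det Q'=49.46\ldots.$$
The vectors $e_1,e_2$ are $Q$-orthogonal to the $r_i$, and together with them span a sublattice of index 5. So $\det Q=a^4\det Q'/5<10230$. The covering radius $\rho$ therefore satisfies
$$\rho^{12}=\det Q\cdot\Big(\frac{2.464800\ldots}{\pi^3/6}\Big)^2<2340,\qquad\text{so}\qquad\rho^2<3.7<2a/3.\tag{17}$$

**Verifying the criterion.** Fix a maximal simplex $S$, and let $H\le W$ be the stabilizer of $\{\pm S\}$. A linear symmetry $g$ of $S$ fixes exactly $1+\operatorname{tr}g$ vertices. For a reflection $g$ we have $1+\operatorname{tr}(-g)=-3$, so $gS\ne-S$. Thus each reflection in $H$ preserves $S$ and fixes five of its seven vertices. The other two differ by a nonzero integer multiple of a root.

Suppose $H$ contained all three transpositions of a triple in $\{1,\dots,5\}$. They would act as the three transpositions of a triple of vertices of $S$. These vertices would form an equilateral triangle of squared circumradius at least $2a/3$, contradicting (17).

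The transpositions in $H$ therefore have pairwise disjoint supports. So some triple in $\{1,\dots,5\}$ supports none of them. Let $W_0\cong S_3$ be the symmetric group of that triple. Then $H\cap W_0$ contains only even permutations.

As a $W_0$-module, $\mathbb R^6$ is the two-dimensional standard module plus four trivial ones. Its symmetric square does not contain the sign representation. Hence
$$\sum_{g\in W_0}\operatorname{sgn}(g)\,Q_{gS}=0.\tag{18}$$
Average (16) over $W$, so that its coefficients are $W$-invariant. Then subtract $\upsilon_S/|H\cap W_0|$ times (18). The pairs $\pm gS$ with $g$ even receive coefficient $0$, those with $g$ odd receive $2\upsilon_S$, and all other coefficients are unchanged. This is a nonnegative representation that omits $\pm S$, as required. ∎
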